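\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\bv}{{\mathbf v}}
\title{The thermodynamic Bethe ansatz and flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The $Y$-system is best known as a rational recursion, but it was discovered as a consequence of a system of nonlinear integral equations. These equations, the thermodynamic Bethe ansatz (TBA), describe the ground state of an integrable field theory in finite volume. Zamolodchikov \cite{Za} extracted the recursion from them and conjectured its periodicity, and in \cite{RTV} both were attached to a pair of Dynkin diagrams. We consider the pairs $X\times A_r$, with $X$ any diagram of type $ADE$.

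The recursion is by now well understood. Its periodicity was established by Fomin and Zelevinsky \cite{FZ} for $X\times A_1$, by Volkov \cite{Vo} and Szenes \cite{Sz} for $A_k\times A_r$, and by Keller \cite{Ke} for all pairs. Szenes rewrites the recursion as the flatness of a connection on a graph, and Shen and Weng \cite{SW} treat $X\times A_r$ using configurations of flags.

Physicists expect much more: the integral equations themselves should compute the Stokes data of flat connections on the complex plane. The prediction comes in three forms. Gaiotto, Moore and Neitzke \cite{GMN1,GMN2,GMN3} conjectured that the flat connections attached to a large solution of Hitchin's equations are governed by integral equations of TBA type. For the affine Toda equations one expects the original TBA, at every value of the volume. This is the massive ODE/IM correspondence (see \cite{AMSV,LZ}, and \cite{DN} for numerical tests). In a limit \cite{Ga} one obtains a statement about ordinary differential equations, which goes back to Dorey and Tateo \cite{DT}, and was formulated for polynomial potentials in \cite{IMS,IKKS}.

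The functional relations behind these predictions are known to hold \cite{MRV}. To turn them into integral equations, one must also show that the functions involved have no zeros in a strip, and control them uniformly there. For second order ordinary equations one can use the exact WKB method (see \cite{Al}). For Hitchin's equations, the leading asymptotics were found by Mochizuki \cite{Mo} and Fredrickson \cite{Fr}. The only case known to us in which the exact equations have been proved is that of $SL_2$ with a quadratic polynomial, due to Tulli \cite{Tu}.

In this paper, we prove all three predictions for $X\times A_r$, starting from a polynomial $P$ with $r+1$ distinct real zeros. The equations of Gaiotto, Moore and Neitzke hold for every large solution of Hitchin's equations lying over a neighborhood of $P$ in the Hitchin base (Theorem \ref{gmnthm}). The TBA holds for the affine Toda equations at every volume (Theorem \ref{todathm}), and for the corresponding ordinary differential equation (Theorem \ref{operthm}).

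Two observations make this possible. First, in the flat metric defined by $P$, every quantity that we need can be computed along a straight line which misses the zeros of $P$. Thus neither turning points nor spectral networks appear. Second, as the volume decreases, the recursion itself prevents zeros from entering the strip.

We should say what is not proved here. We treat one region of the Hitchin base, and do not cross its walls. The angles in Theorem \ref{gmnthm} are produced by the proof. We do not compare them with coordinates on the Prym variety, and we do not go on to compute the hyperk\"ahler metric.

Several ingredients are borrowed. The passage from WKB estimates to a Riemann--Hilbert problem is the strategy proposed in \cite{GMN2}. Lemma \ref{decouple} is a version of the estimates of Simpson \cite{Si} and Mochizuki \cite{Mo}, and \eqref{psisys} is the $\Psi$-system of \cite{DDMST,MRV}. Versions of Proposition \ref{tbaprop} appear in \cite{FKS,HR}, and in type $A$ the solvability of the Toda equations is contained in \cite{LM}. We include proofs in the form that we need.

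\section{The system and the integral equations}

Let $X$ have $k$ nodes and Coxeter number $h$. We write $a\sim b$ for adjacent nodes, and choose colors $\bar a\in\{0,1\}$ so that adjacent nodes have different colors. Let $r\geq1$ and $n=r+1$. The {\em $Y$-system} has variables $Y_{a,s,t}$, where $1\le s\le r$, $t\in\Z$ and $t+s\not\equiv\bar a \pmod 2$, and relations
\begin{equation}\label{ysys}
Y_{a,s,t+1}Y_{a,s,t-1}=\frac{(1+Y_{a,s+1,t})(1+Y_{a,s-1,t})}{\prod_{b\sim a}(1+1/Y_{b,s,t})},
\end{equation}
with $Y_{a,0,t}=Y_{a,n,t}=0$.

\subsection{Weights and charges}
Let $G$ be the simply connected group of type $X$, with Lie algebra $\g$, Cartan subalgebra $\ft$ and root lattice $Q$. Let $V_a$ be the fundamental representation of highest weight $\omega_a$, and write $V_a^*=V_{a^*}$. For $j\equiv\bar a\pmod 2$ define weights $\omega_{a,j}$ by
\begin{equation}\label{rec}
\omega_{a,\bar a}=\omega_a,\qquad \omega_{a,j+1}+\omega_{a,j-1}=\sum_{b\sim a}\omega_{b,j}.
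\end{equation}
Let $(\nu_a)$ be a positive eigenvector of the adjacency matrix of $X$. Its eigenvalue is $2\cos(\pi/h)$, so there is a $\xi\in\ft$ with
\[\omega_{a,j}(\xi)=\nu_ae^{i\pi j/h}.\]
We will use three standard facts about the Coxeter element (cf. \cite{Bo,Ko}).
\\ {\bf Chambers}: The weights with second index $j$ or $j+1$ are the fundamental weights of a Weyl chamber. This open chamber contains $\re(e^{-i\varphi}\xi)$ for $\pi j/h<\varphi<\pi(j+1)/h$. In particular, $\xi$ is regular. For $|\varphi-\pi j/h|<\pi/h$, the function $\mu\mapsto\re(e^{-i\varphi}\mu(\xi))$ on the weights of $V_a$ has a unique maximum, at $\omega_{a,j}$.
\\ {\bf Rotation}: There is a Coxeter element $\mathbf c$ with $\omega_{a,j}\circ\mathbf c=\omega_{a,j+2}$, so that $\mathbf c\,\xi=e^{2\pi i/h}\xi$. Also, $\omega_{a^*,j+h}=-\omega_{a,j}$.
\\ {\bf Roots}: The differences $\omega_{a,j+1}-\omega_{a,j-1}$, with $0\le j<2h$, run once through the roots. Those with two consecutive values of $j$ form a basis of $Q$.

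Let $\Gamma=Q^r$, and let the {\em charge} $\gamma_{a,s,t}\in\Gamma$ be the root $\omega_{a,t-s+1}-\omega_{a,t-s-1}$, placed in the $s$th summand. The charges satisfy the recursion \eqref{rec} in $t$. We call those with a given $t$ a {\em slice}. Two consecutive slices form a basis of $\Gamma$. Define a skew form on $\Gamma$ which vanishes on each slice by
\[
\langle\gamma_{a,s,t+1},\gamma_{b,s',t}\rangle=
\begin{cases}1&\text{if }a=b,\ |s-s'|=1,\\ -1&\text{if }a\sim b,\ s=s',\\0&\text{otherwise.}\end{cases}
\]
If these conditions hold for one $t$, then they hold for all $t$, because the adjacency matrices in the directions $a$ and $s$ commute.

\subsection{The equations of Gaiotto, Moore and Neitzke}
Suppose that the $Y_{a,s,t}$ are functions of $\theta\in\C$ satisfying \eqref{ysys}, and let $\ell_t$ be the line $\im\theta=\pi t/h$. Between $\ell_t$ and $\ell_{t+1}$, define functions $\X_\gamma(\theta)$, multiplicative in $\gamma\in\Gamma$, by requiring that $\X_{\gamma_{a,s,t'}}=Y_{a,s,t'}$ for $t'=t,t+1$. Then \eqref{ysys} says exactly that on $\ell_t$
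\begin{equation}\label{jump}
\X_\gamma^{\rm above}=\X_\gamma^{\rm below}\prod_{\gamma'\text{ in slice }t}(1+\X_{\gamma'})^{\langle\gamma,\gamma'\rangle}.
\end{equation}
Given $R>0$ and homomorphisms $Z:\Gamma\to\C$ and $\chi:\Gamma\to\R/2\pi\Z$, the equations of \cite{GMN1} are
\begin{equation}\label{gmn}
\X_\gamma(\theta)=\exp\big(-RZ_\gamma e^{-\theta}-R\bar Z_\gamma e^{\theta}+i\chi_\gamma+J_\gamma(\theta)\big),
\end{equation}
where
\[
J_\gamma(\theta)=\sum_{t=0}^{2h-1}\ \sum_{\gamma'\text{ in slice }t}\frac{\langle\gamma,\gamma'\rangle}{4\pi i}\int_{\ell_t}\coth\frac{\theta'-\theta}2\,\log\big(1+\X_{\gamma'}(\theta')\big)\,d\theta'.
\]

\subsection{The TBA equations}
Given continuous functions $d_{a,s}\ge0$ on $\R$, the TBA equations for bounded real functions $q_{a,s}$ are
\begin{equation}\label{tba}
q_{a,s}=\varsigma*\Big(\sum_{b\sim a}(q_{b,s}-L_{b,s})+L_{a,s+1}+L_{a,s-1}\Big),\qquad \varsigma(\theta)=\frac{h}{4\pi\cosh(h\theta/2)}.
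\end{equation}
Here $y_{a,s}=\exp(q_{a,s}-d_{a,s})$, $L_{a,s}=\log(1+y_{a,s})$, and $L_{a,0}=L_{a,n}=0$. We refer to $y$ as the solution with {\em driving term} $d$.

\begin{prop}\label{tbaprop}
The equations \eqref{tba} have a unique bounded solution. If the driving terms converge pointwise, then so do the solutions.
\end{prop}

\begin{proof}
Consider the norm
\[\|q\|=\sum_{a,s}\nu_a\sin\frac{\pi s}n\int_\R|q_{a,s}(\theta)|\,e^{-\epsilon|\theta-\theta_0|}d\theta.\]
If $q_{a,s}(\theta)$ changes by $\Delta$, then $L_{a,s}$ changes by $x\Delta$ and $q_{a,s}-L_{a,s}$ by $(1-x)\Delta$, for some $x\in[0,1]$. Our weights are eigenvectors of the two adjacency matrices, with eigenvalues $2\cos(\pi/h)$ and $2\cos(\pi/n)$, and $\int\varsigma=1/2$. Hence for small $\epsilon$ the right hand side of \eqref{tba} is a contraction, uniformly in $d$ and $\theta_0$. Its value at $q=0$ is uniformly bounded. Thus there is a unique fixed point, and its norm is bounded uniformly in $\theta_0$. Equation \eqref{tba} turns this into a pointwise bound. The last claim follows from the contraction property and dominated convergence.
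\end{proof}

\section{The connection and the formulation of the results}

\subsection{The flat metric}
Fix a real polynomial $P$ of degree $n$, with positive leading coefficient and zeros $x_1>\dots>x_n$. These cut the real axis into intervals $I_0,\dots,I_n$, numbered from the right. Put
\[m_s=\int_{I_s}|P|^{1/h}dz\quad(1\le s\le r),\qquad m=\min m_s,\qquad M_{a,s}=2\nu_am_s\sin\frac\pi h.\]
We measure lengths in the metric $|P|^{2/h}|dz|^2$, and denote by $\varrho$ the distance to the zeros of $P$.

Let $w=\int P^{1/h}dz$, with the branch which is positive on $I_0$. We continue $w$ from $I_0$ to the upper and lower half-planes, and on to the universal cover of a neighborhood of infinity. At a point $p\in I_s$ there are two boundary values, marked by $p^\pm$, and $\arg P^{1/h}(p^\pm)=\pm\pi s/h$.

A {\em ray} is a half-line in the coordinate $w$, and its {\em direction} is $\lim\arg w\in\R$. Since $w\sim\mathrm{const}\cdot z^{1+n/h}$, a full turn in the $z$-plane changes the direction by $2\pi(1+n/h)$. For each $\varphi$, a half-plane $\re(e^{-i\varphi}w)\geq L$ with large $L$ lies in the cover, and on it $\varrho\ge\re(e^{-i\varphi}w)-L$.

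\subsection{Hitchin's equations}
Let $\phi:\C\to\g$ be holomorphic and $\Phi=\phi\,dz$. Consider a Hermitian metric on the trivial $G$-bundle, i.e. a reduction to a maximal compact subgroup, with Chern connection $D$. We assume that
\begin{equation}\label{hitchin}
F_D+R^2[\Phi,\Phi^*]=0,
\end{equation}
and impose no condition on the metric at infinity. The connections
\[\nabla_\theta=D+R\zeta^{-1}\Phi+R\zeta\Phi^*,\qquad\zeta=ie^\theta,\]
are then flat.

Let $p_1,\dots,p_k$ be basic invariant polynomials on $\g$, of degrees $d_1\le\dots<d_k=h$. We have $p_i(\xi)=0$ for $i<k$, and we normalize $p_k(\xi)=1$. We say that $\phi$ is {\em $\delta$-close to $P$} if each $p_i(\phi)$ is a polynomial of degree at most $nd_i/h$, and the coefficients of $(p_1(\phi),\dots,p_k(\phi))$ are within $\delta$ of those of $(0,\dots,0,P)$. From now on we assume this, with $\delta$ small in terms of $X$ and $P$.

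On the set $\varrho\ge m/8$, the field $\Phi$ is then conjugate to $\lambda\,dw$, for a unique holomorphic $\ft$-valued function $\lambda=\xi+O(\delta)$. Let $F=\int\lambda\,dw$. By uniqueness, the boundary values on $I_s$ satisfy $dF(p^+)=\mathbf c^s\,dF(p^-)$. Therefore
\[C_{a,s,t}=\omega_{a,t-s}(F(p^+))-\omega_{a,t+s}(F(p^-))\]
does not depend on $p\in I_s$. Define the {\em periods} by
\begin{equation}\label{period}
iZ_{\gamma_{a,s,t}}=C_{a,s-1,t}+C_{a,s+1,t}-\sum_{b\sim a}C_{b,s,t}.
\end{equation}
By \eqref{rec}, $Z$ extends linearly to $\Gamma$, and it is unchanged if we add different constants to $F$ in the two half-planes. If $\lambda=\xi$, we may thus measure $w$ from $x_s$ in both half-planes. Then only $C_{a,s+1,t}$ survives, and it equals $iM_{a,s}e^{i\pi t/h}$. In general,
\begin{equation}\label{zapprox}
Z_{\gamma_{a,s,t}}=M_{a,s}e^{i\pi t/h}+O(\delta).
\end{equation}

Now we introduce the Stokes data. Put
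\[\varphi_j=\im\theta+\frac\pi2-\frac{\pi j}h.\]
We will see in Lemma \ref{recessive} that for $j\equiv\bar a$ there is a flat section $\psi_{a,j}$ of $V_a$, unique up to a scalar, which decays faster than all others along rays of direction $\varphi_j$. Similarly, there is such a section $\check\psi_{a,j}$ of $V_a^*$ for the direction $\varphi_j-\pi$. Their pairings
\[T_{a,s,t}=(\check\psi_{a,t+s},\psi_{a,t-s})\]
do not depend on $z$. Define $Y_{a,s,t}(\theta)$ by the cross-ratio
\begin{equation}\label{cross}
\frac{Y_{a,s,t}}{1+Y_{a,s,t}}=\frac{T_{a,s-1,t}\,T_{a,s+1,t}}{T_{a,s,t-1}\,T_{a,s,t+1}},
\end{equation}
in which the scalars cancel.

\begin{theorem}\label{gmnthm}
There are $\delta,R_0>0$, depending only on $X$ and $P$, with the following property. For any solution of \eqref{hitchin} with $R\ge R_0$ and $\phi$ $\delta$-close to $P$, the cross-ratios \eqref{cross} satisfy the $Y$-system, and the corresponding functions $\X_\gamma$ satisfy \eqref{gmn}, with the periods \eqref{period} and some homomorphism $\chi$.
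\end{theorem}

Note that adding $2(h+n)$ to $t$ turns all the rays once around the $z$-plane. This is the periodicity of the $Y$-system.

\subsection{The cyclic case}
Let $e_a,f_a$ be Chevalley generators, and let $\dagger$ be the antilinear anti-involution exchanging them. Let $\alpha_0$ be the lowest root, and write $\sum_{a=0}^k\mathsf n_a\alpha_a=0$ with $\mathsf n_0=1$. Let $\sigma$ be the antilinear automorphism of $\g$ with $\sigma e_a=-e_{a^*}$ and $\sigma f_a=-f_{a^*}$. Choose a highest root vector $f_0$ with $[f_0^\dagger,f_0]=\alpha_0^\vee$ and $\sigma f_0=-f_0$. It is unique up to sign. With $\rho^\vee$ the half-sum of the positive coroots, put
\[\Lambda=\sum_{a=0}^k\sqrt{\mathsf n_a}\,f_a,\qquad\Omega=\exp(2\pi i\rho^\vee/h).\]
Then $[\Lambda,\Lambda^\dagger]=0$ and $\Ad_\Omega\Lambda=e^{-2\pi i/h}\Lambda$. Hence $\Lambda$ is semisimple, $p_i(\Lambda)=0$ for $i<k$, and so $\Lambda$ is conjugate to a multiple $\tau\xi$ with $\tau\ne0$. Since $\sigma\Lambda=-\Lambda$, the spectrum of $\Lambda$ in $V_a$ is symmetric about the real axis, and thus $\tau^h$ is real. Changing the sign of $f_0$ changes the sign of $\tau^h$. We choose this sign, and the scale of $\nu$, so that $\Lambda$ is conjugate to $\xi$.

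Let $P_0=P$ and $P_a=1$ for $a\ne0$. The {\em cyclic} Higgs field is
\[\phi=\sum_{a=0}^k\sqrt{\mathsf n_a}\,P_af_a,\]
and for it $\lambda=\xi$. For a metric $e^u$, with $u$ taking values in the real span of the coroots, \eqref{hitchin} is the affine Toda equation
\begin{equation}\label{toda}
\partial_z\partial_{\bar z}u=-R^2\sum_{a=0}^k\mathsf n_a|P_a|^2e^{-\alpha_a(u)}\alpha_a^\vee.
\end{equation}

\begin{theorem}\label{todathm}
For every $R>0$, equation \eqref{toda} has a unique smooth solution on $\C$. For the corresponding connection, the function
\[y_{a,s}(\theta)=Y_{a,s,t}(\theta+i\pi t/h)\]
does not depend on $t$, and has no zeros or poles for $|\im\theta|\le\pi/h$. On the real line, $y$ is the solution of the TBA equations with driving term $2RM_{a,s}\cosh\theta$.
\end{theorem}

\begin{theorem}\label{operthm}
Define $y_{a,s}$ in the same way for the ordinary differential equation $d\psi/dz+\zeta^{-1}\phi\,\psi=0$, with $\phi$ cyclic. On the real line, $y$ is the solution of the TBA equations with driving term $M_{a,s}e^{-\theta}$.
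\end{theorem}

For $X=A_k$, the last equation is equivalent to $\zeta^{k+1}\psi^{(k+1)}=\pm P\psi$.

\section{Flat sections}

The letters $c,C$ denote positive constants. They may depend on $X$, on $P$, and on the lower bounds $\varrho_0$ and $R_1$ below, but not on the solution.

\subsection{Decoupling}
Write $\Phi=\phi_w\,dw$. In any fixed representation, conjugating the weight decomposition by an element which takes $\lambda$ to $\phi_w$ gives holomorphic projections $\pi_\mu$, with $\phi_w=\sum_\mu\mu(\lambda)\pi_\mu$. The first step is to see that these are almost orthogonal and almost parallel.

\begin{lemma}\label{decouple}
Fix $\varrho_0>0$. Wherever $\varrho\ge m/4$ and $R\varrho\ge\varrho_0$, we have $|\phi_w|+|\pi_\mu|\le C$ and
\[|\pi_\mu-\pi_\mu^*|+\Big|\phi_w^*-\sum_{\mu'}\overline{\mu'(\lambda)}\,\pi_{\mu'}\Big|+R^{-1}|D\pi_\mu|\le Ce^{-cR\varrho}.\]
For cyclic $\phi$, the condition $\varrho\ge m/4$ may be dropped.
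\end{lemma}

\begin{proof}
After rescaling $w$, we may assume that $R=1$, and that we are at the center of a flat disc of radius $L\geq\varrho_0/2$ on which $\lambda$ is close to $\xi$. Here $L$ is the original $R\varrho/2$. We write $\phi$ for $\phi_w$. If $\eta$ is a holomorphic section of the adjoint bundle commuting with $\phi$, then \eqref{hitchin} gives
\begin{equation}\label{bochner}
D_{\bar w}D_w\eta=[[\phi,\phi^*],\eta],\qquad
\partial_w\partial_{\bar w}|\eta|^2=|D_w\eta|^2+|[\phi^*,\eta]|^2.
\end{equation}

First take $\eta=\phi$, and let $K$ bound the eigenvalues of $\phi$. A nonzero nilpotent element is never normal, so by homogeneity $|[\phi,\phi^*]|^2\ge c|\phi|^4-CK^4$. The Keller--Osserman estimate \cite{Os} now yields
\begin{equation}\label{ko}
|\phi|\le C(K+1/L)
\end{equation}
on the concentric disc of radius $3L/4$. This step is valid on any disc, in any holomorphic coordinate.

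Next, let $\eta$ be the conjugate of $\xi$ by an element which takes $\lambda$ to $\phi$. By the Iwasawa decomposition, at each point there is a unitary frame in which
\[\phi=\Ad_{\mathsf b}\lambda,\qquad\eta=\Ad_{\mathsf b}\xi=\xi+\eta_+,\]
with $\mathsf b$ upper unipotent. Since $\lambda$ is uniformly regular, \eqref{ko} bounds $\mathsf b$, and $|\mathsf b-1|\le C|\eta_+|$. The operator $\operatorname{ad}\phi^*$ preserves the lower Borel subalgebra. On the quotient it is triangular with eigenvalues $\overline{\alpha(\lambda)}$, and so has a bounded inverse. Thus $|[\phi^*,\eta]|\ge c|\eta_+|$. As $|\eta_+|^2=|\eta|^2-|\xi|^2$, we obtain
\[\partial_w\partial_{\bar w}|\eta_+|^2\ge|D_w\eta|^2+c|\eta_+|^2.\]
By the maximum principle, $|\eta_+|\le Ce^{-cL}$ on the disc of radius $L/2$. This proves everything except the bound on $D\pi_\mu$.

Integrating the last inequality against a cutoff function bounds $D_w\eta$ in $L^2$ by $Ce^{-cL}$, on a disc of fixed radius. The first equation of \eqref{bochner} gives the same bound on $D_{\bar w}D_w\eta$ pointwise. The curvature is bounded, so the interior estimates for $\bar\partial$ give $|D_w\eta|\le Ce^{-cL}$ at the center. Finally, $D_{\bar w}\eta=0$, and $\pi_\mu$ is a smooth equivariant function of $\eta$.
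\end{proof}

\subsection{Recessive sections}
Fix $R_1>0$, and assume that $R\ge R_1$. For $Z\in\C$ put
\[E_\theta(Z)=R\re(\zeta^{-1}Z+\zeta\bar Z)=2R\cosh(\re\theta)\,\im(e^{-i\im\theta}Z).\]
We consider the following representations $V$, each with a distinguished weight $\mu$ of multiplicity one:
\[(V_a,\ \omega_{a,j}),\qquad(\wedge^2V_a,\ \omega_{a,j-1}+\omega_{a,j+1}),\qquad\Big(\bigotimes_{b\sim a}V_b,\ \sum_{b\sim a}\omega_{b,j}\Big).\]
Their {\em central direction} is $\varphi_j$. We also consider their duals, with the weight $-\mu$ and the central direction $\varphi_j-\pi$. A direction is {\em admissible} if it is within $2\pi/3h$ of the central one.

Put $E=E_\theta(\mu(F))$, and let a prime denote the derivative with respect to arc length. By the chamber property, if $\delta$ is small, then along a segment of admissible direction
\[E'-E_\theta(\mu'(F))'\ge g:=cR\cosh(\re\theta)\]
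for all other weights $\mu'$ of $V$. For a flat section $\psi$, let
\[A=e^{E}|\pi_\mu\psi|,\qquad B=e^{E}\Big(\sum_{\mu'\ne\mu}|\pi_{\mu'}\psi|^2\Big)^{1/2}.\]
Now differentiate $\pi_{\mu'}\psi$ using $\nabla_\theta\psi=0$. The term $\zeta^{-1}\Phi$ is exactly diagonal, and Lemma \ref{decouple} controls the other terms. Where $\varrho\ge m/4$, we obtain
\begin{equation}\label{ineq}
|A'|\le\varepsilon(A+B),\qquad B'\ge gB-\varepsilon(A+B),
\end{equation}
with $\varepsilon=C(1+|\zeta|)Re^{-cR\varrho}$.

\begin{lemma}\label{recessive}
There is a unique line of flat sections $\psi$ of $V$ for which $e^E|\psi|$ is bounded along admissible rays; all other sections are exponentially larger. This line depends holomorphically on $\theta$. For $\psi\neq0$ in it, $e^E|\psi|$ has the same limit $N(\psi)>0$ along all admissible rays.

Moreover, let $0<\kappa\le1$, and suppose that $\varrho\ge m/4$ and $4\varepsilon<\kappa g$ along an admissible ray. Then at its origin
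\begin{equation}\label{cone}
B\le\kappa A,\qquad|\log(A/N(\psi))|\le2\int\varepsilon,
\end{equation}
where the integral is taken along the ray.
\end{lemma}

\begin{proof}
Suppose that $4\varepsilon<\kappa g$. By \eqref{ineq}, we have $(B-\kappa A)'>0$ whenever $B=\kappa A$. Thus the cone $B\le\kappa A$ is preserved when we move backwards in an admissible direction. Inside the cone $|A'|\le2\varepsilon A$, while outside it $B'\ge gB/2$.

Fix a ray of central direction which lies far out. Transport the image of $\pi_\mu$ back from a point tending to infinity on this ray. Any limit of these lines stays in the cone along the entire ray, and for it $A$ converges to a positive limit. The sections with $e^E|\psi|$ bounded on the ray form a vector space contained in the cone. This space meets $\ker\pi_\mu$ trivially, so it is a line. Any other section leaves the cone, and then $B$ grows exponentially.

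The transported lines are holomorphic in $\theta$, lie in a bounded affine chart, and converge by uniqueness. Hence their limit is holomorphic. We may take $\kappa$ arbitrarily small far out on the ray, so $e^E|\psi|$ has the same limit as $A$.

Finally, take any admissible ray. Follow it far into the half-plane around the central direction, and then join it to our fixed ray by an admissible segment. The integral of $\varepsilon$ over this segment tends to zero as its starting point recedes. Moving backwards along the resulting path proves \eqref{cone}, and shows that the line and $N(\psi)$ do not depend on the ray.
\end{proof}

We call these sections {\em recessive}. In particular, $\psi_{a,j}$ and $\check\psi_{a,j}$ are now defined.

\subsection{The $T$-system}
The representations $\bigotimes_{b\sim a}V_b$ and $\wedge^2V_a$ have the same highest weight. Let $\iota$ be the projection of the first onto its highest component, followed by an embedding into the second. Define $\check\iota$ similarly for the duals, and scale it so that the pairing of the highest components is preserved.

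\begin{prop}\label{tprop}
The sections $\psi_{a,j},\check\psi_{a,j}$ can be chosen entire and nowhere zero in $\theta$, in such a way that
\begin{equation}\label{tsys}
T_{a,s,t-1}T_{a,s,t+1}=T_{a,s-1,t}T_{a,s+1,t}+\prod_{b\sim a}T_{b,s,t}.
\end{equation}
The ratio $N(\psi_{a,j-1})N(\psi_{a,j+1})/\prod_{b\sim a}N(\psi_{b,j})$ is then a constant depending only on $\iota$, and similarly for $\check\psi$.
\end{prop}

\begin{proof}
Let a point tend to infinity along a ray of direction $\varphi_j$. The rays issuing from this point in the directions $\varphi_j\mp\pi/2h$ are admissible for $\psi_{a,j\pm1}$. By \eqref{cone}, these two sections become asymptotic to the weight lines $\omega_{a,j\pm1}$, which become orthogonal. Hence $\psi_{a,j-1}\wedge\psi_{a,j+1}$ is recessive, with $N=N(\psi_{a,j-1})N(\psi_{a,j+1})$.

The section $\bigotimes_b\psi_{b,j}$ is recessive as well, and so are its projection to the highest component and its image under $\iota$. By uniqueness, it lies in the highest component, and its image is a nonzero multiple of $\psi_{a,j-1}\wedge\psi_{a,j+1}$. Choose entire generators of our lines for $j=0,1$. Then normalize the remaining ones recursively by
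\begin{equation}\label{psisys}
\psi_{a,j-1}\wedge\psi_{a,j+1}=\iota\Big(\bigotimes_{b\sim a}\psi_{b,j}\Big),
\end{equation}
and do the same for $\check\psi$. Pairing \eqref{psisys} at $j=t-s$ with its dual at $j=t+s$ gives \eqref{tsys}.
\end{proof}

We record two symmetries. The connection is $2\pi i$-periodic in $\theta$. Also, the Hermitian metric defines an antilinear isometry $V_a\to V_a^*$, which takes $\nabla_\theta$-flat sections to $\nabla_{i\pi-\bar\theta}$-flat sections. Recessive lines are characterized by their decay, so they are respected by both operations. Hence
\begin{equation}\label{sym}
Y_{a,s,t+2h}(\theta+2\pi i)=Y_{a,s,t}(\theta),\qquad Y_{a^*,s,t+h}(i\pi-\bar\theta)=\overline{Y_{a,s,t}(\theta)},
\end{equation}
and the zeros of the functions $T$ correspond in the same way.

\section{Boundary conditions and straight lines}

Now we come to the place where the reality of the zeros of $P$ is used. The flat metric is complete, with cone angles $2\pi(1+1/h)$. Thus the plane is a $\mathrm{CAT}(0)$ space, and the real axis is a geodesic in it.

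Let $p\in I_s$ with $\varrho(p)\ge m/2$. Consider a ray from $p$ which makes an angle of at least $\pi/6$ with the directions from $p$ to the zeros. By the comparison law of cosines, at distance $l$ along this ray we have
\begin{equation}\label{dist}
\varrho\ge\tfrac12\max(l,\varrho(p)).
\end{equation}
In particular, the ray never meets a zero. Sliding it along the real axis from $I_0$, we see that the upper and lower normals at $p$, rotated by an angle $\beta$, have directions
\[\pm\Big(\frac\pi2+\frac{\pi s}h\Big)+\beta.\]
If $\im\theta=\pi t/h+\beta$, these are precisely the central directions of $\psi_{a,t-s}$ and $\check\psi_{a,t+s}$. Thus $T_{a,s,t}$ can be computed along a single straight line crossing $I_s$.

Let $S_t$ be the strip $|\im\theta-\pi t/h|\le4\pi/3h$.

\begin{prop}\label{asym}
\begin{enumerate}
\item We have $T_{a,-1,t}=T_{a,n+1,t}=0$, and $T_{a,0,t}$ and $T_{a,n,t}$ have no zeros in $S_t$.
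\item For each $R_1>0$ there are $K$ and $C$ with the following property. If $R\ge R_1$, $R\cosh(\re\theta)\ge K$ and $\theta\in S_t$, then $T_{a,s,t}(\theta)\ne0$ for $0\le s\le n$, and for $\gamma=\gamma_{a,s,t}$
\[C^{-1}\le\big|Y_{a,s,t}(\theta)\exp(RZ_\gamma e^{-\theta}+R\bar Z_\gamma e^\theta)\big|\le C.\]
\end{enumerate}
\end{prop}

\begin{proof}
We begin with (2). By \eqref{sym}, we may assume that $|\zeta|\le1$. Write $\im\theta=\pi t/h+\beta$. Take $p\in I_s$ with $\varrho(p)\geq m/2$, and rotate the two normals at $p$ by $\beta/2$. Since $|\beta/2|\le2\pi/3h\le\pi/3$, the two rays are admissible and satisfy \eqref{dist}. Along them $\int\varepsilon\le C$, and
\[\varepsilon/g\le Ce^{-cRm/4}/\cosh(\re\theta),\]
which is as small as we like when $K$ is large. Thus \eqref{cone} holds at $p$ for both sections, with a small $\kappa$.

At $p$, the weight line $\omega_{a,t-s}$ of the upper branch coincides with the weight line $\omega_{a,t+s}$ of the lower branch. The leading components of our two sections therefore lie in dual lines. As the projections are bounded, the pairing of these components is comparable to the product of their norms. The remaining components contribute at most $C\kappa^2$ times this product. We conclude that, up to a factor bounded above and below,
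\begin{equation}\label{tasym}
|T_{a,s,t}|\asymp N(\psi_{a,t-s})\,N(\check\psi_{a,t+s})\,e^{-E_\theta(C_{a,s,t})}.
\end{equation}
By \eqref{cross} and \eqref{tsys},
\begin{equation}\label{yt}
Y_{a,s,t}=T_{a,s-1,t}T_{a,s+1,t}\Big/\prod_{b\sim a}T_{b,s,t}.
\end{equation}
The factors $N$ cancel in this ratio by Proposition \ref{tprop}, and \eqref{period} gives (2).

For $s=0$ and $s=n$ we may send $p$ to infinity. Then $\varepsilon\to0$, so \eqref{tasym} holds for all $R$ and all $\theta\in S_t$.

Finally, let $\theta\in\ell_t$, and let $p\to+\infty$ in $I_0$. The central rays of $\psi_{a,t+1}$ and $\check\psi_{a,t-1}$ from $p$ point away from the zeros. So \eqref{cone} gives
\[|T_{a,-1,t}|\le C_\theta\exp\big(-E_\theta((\omega_{a,t+1}-\omega_{a,t-1})F(p))\big),\]
with $C_\theta$ independent of $p$. We have $(\omega_{a,t+1}-\omega_{a,t-1})(\xi)=2i\nu_ae^{i\pi t/h}\sin(\pi/h)$, so the right hand side tends to zero. Thus $T_{a,-1,t}$ vanishes on $\ell_t$, and hence everywhere. The same argument with $p\to-\infty$ in $I_n$ applies to $T_{a,n+1,t}$.
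\end{proof}

In particular, the functions $Y_{a,s,t}$ are meromorphic and not identically zero. By \eqref{tsys} and \eqref{yt}, the product $T_{a,s,t-1}T_{a,s,t+1}$ equals both
\begin{equation}\label{two}
(1+Y_{a,s,t})\prod_{b\sim a}T_{b,s,t}\quad\text{and}\quad(1+1/Y_{a,s,t})\,T_{a,s-1,t}T_{a,s+1,t}.
\end{equation}
The first expression is also valid for $s=0,n$, with $Y=0$. In the product $Y_{a,s,t+1}Y_{a,s,t-1}$, use the first expression in the numerator and the second in the denominator. The result is \eqref{ysys}.

\section{The completion of the proof}

\subsection{Large $R$}
We prove Theorem \ref{gmnthm}. Take $R_1=1$ and $R_0\ge K$. By Proposition \ref{asym}, each $Y_{a,s,t}$ is holomorphic and nonzero in $S_t$. By \eqref{zapprox}, if $\delta$ is small and $R_0$ is large, then
\[|Y_{a,s,t}(\theta)|\le Ce^{-cR\cosh(\re\theta)}<\tfrac12\]
in a strip around $\ell_t$. Hence $J_\gamma$ is defined and $2\pi i$-periodic. It is bounded, since near $\ell_t$ we can shift the contour. By the Plemelj formula, $e^{J_\gamma}$ has the jumps \eqref{jump}. Therefore
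\[K_\gamma=\X_\gamma\exp\big(RZ_\gamma e^{-\theta}+R\bar Z_\gamma e^\theta-J_\gamma\big)\]
is an entire function of $\theta$. It is periodic by \eqref{sym} and bounded by Proposition \ref{asym}, so it is a constant. This constant is multiplicative in $\gamma$.

Since $\gamma_{a^*,s,t+h}=-\gamma_{a,s,t}$, the second symmetry in \eqref{sym} says that $\X_{-\gamma}(i\pi-\bar\theta)=\overline{\X_\gamma(\theta)}$. Substituting this into the integrals gives the same identity for $J$, and it clearly holds for $Z_\gamma e^{-\theta}+\bar Z_\gamma e^\theta$. Thus $K_\gamma^{-1}=K_{-\gamma}=\overline{K_\gamma}$, and so $K_\gamma=e^{i\chi_\gamma}$ with $\chi_\gamma$ real. \qed

\subsection{All values of $R$}
From now on $\phi$ is cyclic. Let
\[u_\infty=-\tfrac2h\log|P|\,\rho^\vee,\qquad\tilde u=u-u_\infty.\]

\begin{lemma}\label{exist}
Equation \eqref{toda} has a unique solution on $\C$, which depends continuously on $R$ in the $C^\infty_{\rm loc}$ topology. Where $R\varrho\ge\varrho_0$, it satisfies
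\begin{equation}\label{udecay}
|\tilde u|+R^{-1}|\partial_w\tilde u|\le Ce^{-cR\varrho}.
\end{equation}
\end{lemma}

\begin{proof}
The right hand side of \eqref{toda} is the gradient of a convex function of $u$. So the Dirichlet problem on a disc can be solved by minimization, and $|u-u'|^2$ is subharmonic for any two solutions.

By \eqref{ko}, the quantities $|P_a|^2e^{-\alpha_a(u)}$ are locally bounded, uniformly over all solutions on large discs and over $R$ in a compact set. Since $\sum\mathsf n_a\alpha_a=0$, this bounds $u$ away from the zeros of $P$. It also bounds $\partial_z\partial_{\bar z}u$, and hence $u$, near the zeros. These solutions thus form a precompact family, and an exhaustion of $\C$ by discs gives existence.

For any solution on $\C$, Lemma \ref{decouple} shows that $\tilde u$ is bounded where $R\varrho\geq\varrho_0$, and that
\[[\phi_w,\phi_w^*]=-\sum_a\mathsf n_ae^{-\alpha_a(\tilde u)}\alpha_a^\vee=O(e^{-cR\varrho}).\]
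This sum is the gradient of a strictly convex function with minimum at $\tilde u=0$. The bound on $\tilde u$ follows, and \eqref{toda} then gives the bound on its derivative. Uniqueness follows from the maximum principle, and continuity from uniqueness and precompactness.
\end{proof}

The recessive lines now depend continuously on $(R,\theta)$. Indeed, a limit of recessive lines stays in the cone of Lemma \ref{recessive} along a ray, and so it is recessive.

We also have two new symmetries. The constant gauge transformation $\Omega$ takes $\nabla_\theta$ to $\nabla_{\theta+2\pi i/h}$. Next, $\sigma u(\bar z)=u(z)$ by uniqueness, and $\sigma$ induces antilinear isometries $V_a\to V_a^*$. Combined with $z\mapsto\bar z$, these take $\nabla_\theta$-flat sections to $\nabla_{\bar\theta}$-flat sections, and exchange the lines of $\psi_{a,j}$ and $\check\psi_{a,-j}$. Thus
\[Y_{a,s,t+2}(\theta+2\pi i/h)=Y_{a,s,t}(\theta),\qquad Y_{a,s,-t}(\bar\theta)=\overline{Y_{a,s,t}(\theta)}.\]
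It follows that $y_{a,s}$ does not depend on $t$, and that $Y_{a,s,t}$ is real on $\ell_t$.

\begin{lemma}\label{positive}
For large $R$, the function $Y_{a,s,t}$ is positive on $\ell_t$.
\end{lemma}

\begin{proof}
In the {\em flat frame}, defined by writing $\psi=P^{\rho^\vee/h}\tilde\psi$, the connection is
\begin{equation}\label{frame}
d+\partial\tilde u+R\zeta^{-1}\Lambda\,dw+R\zeta\,\Ad_{e^{-\tilde u}}\Lambda^\dagger\,d\bar w,
\end{equation}
and on $I_s$ we have $\tilde\psi(p^-)=\Omega^s\tilde\psi(p^+)$. Choose eigenvectors $\bv_{a,j}\in V_a$ of $\Lambda$, with eigenvalues $\nu_ae^{i\pi j/h}$, so that $\bv_{a,j+2}=\Omega\bv_{a,j}$. Let $\check\bv_{a,j}$ be the dual eigenvectors, with $(\check\bv_{a,j},\bv_{a,j})=1$.

Take $\theta=i\pi t/h$, so that $|\zeta|=1$. By \eqref{udecay}, the connection \eqref{frame} differs by $O(\varepsilon)$ from a constant connection, for which $e^{-E}\bv_{a,j}$ is flat. Thus the proof of Lemma \ref{recessive} applies to the complex coefficient of $\bv_{a,j}$ in $e^E\tilde\psi_{a,j}$, and not only to its modulus.

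Along the rays used in Proposition \ref{asym}, both $\varepsilon/g$ and $\int\varepsilon$ tend to zero as $R\to\infty$. So we can scale our sections to have $\tilde\psi_{a,j}=e^{-E}(\bv_{a,j}+o(1))$ at the origins of all these rays, and similarly for $\check\psi$. Since $\Omega^s\bv_{a,t-s}=\bv_{a,t+s}$, each of the four pairings in \eqref{cross} is a positive number times $1+o(1)$. As $Y_{a,s,t}$ is real and small, it is positive at this point. It has no zeros or poles on $\ell_t$, so it is positive on the whole line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{todathm}]
Call $R$ {\em good} if, for $0\le s\le n$, the functions $T_{a,s,t}$ have no zeros in the closed strips $|\im\theta-\pi t/h|\le\pi/h$. By symmetry, only finitely many of them need to be considered. Large values of $R$ are good. The good set is open: Proposition \ref{asym} excludes zeros with $|\re\theta|$ large, locally uniformly in $R$, and the rest of each strip is compact.

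Let $(R^*,\infty)$ be the largest good half-line, and suppose that $R^*>0$. For $R>R^*$, the function $Y_{a,s,t}$ is real, finite and nonzero on $\ell_t$. By Lemma \ref{positive} and continuity, it is positive there.

Now let $R=R^*$. The functions $T$ do not vanish identically, so by Hurwitz's theorem they have no zeros in the open strips. Thus $Y_{a,s,t}$ is still finite and nonzero on $\ell_t$, and hence positive. But then \eqref{two} shows that
\[T_{a,s,t-1}T_{a,s,t+1}\ne0\quad\text{on }\ell_t,\]
and $\ell_t$ is a boundary line of the strips of these two functions. So there are no zeros on the boundaries either, and $R^*$ is good. This contradicts openness. We conclude that every $R$ is good, and that $y_{a,s}>0$ on $\R$.

It remains to integrate the recursion. The function
\[q_{a,s}=\log y_{a,s}+2RM_{a,s}\cosh\theta\]
is holomorphic for $|\im\theta|\le\pi/h$ and real on $\R$. Its real part is bounded by Proposition \ref{asym}. For real $\theta$, take the logarithm of the absolute value of \eqref{ysys}, and use $\sum_{b\sim a}M_{b,s}=2\cos(\pi/h)M_{a,s}$. We obtain
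\[\re q_{a,s}\Big(\theta+\frac{i\pi}h\Big)+\re q_{a,s}\Big(\theta-\frac{i\pi}h\Big)=\sum_{b\sim a}(q_{b,s}-L_{b,s})+L_{a,s+1}+L_{a,s-1}.\]
The Poisson kernel of the strip on its middle line is $\varsigma$, so this gives \eqref{tba}.
\end{proof}

\subsection{The limit $R\to0$}
We prove Theorem \ref{operthm}. Replace $\theta$ by $\theta+\log R$. The driving term becomes $M_{a,s}(e^{-\theta}+R^2e^\theta)$, so by Proposition \ref{tbaprop} the solutions of the TBA converge to the one in the theorem. The connection becomes
\[d+\partial u+\zeta^{-1}\phi\,dz+R^2\zeta\phi^*d\bar z,\]
and we have to show that its cross-ratios converge to those of $d+\zeta^{-1}\phi\,dz$.

Put $L=R^{-h/(h+n)}$. On the disc $|z|\le L$, the eigenvalues of $R\phi$ are $O(1/L)$. By \eqref{ko},
\[R^2|P_a|^2e^{-\alpha_a(u)}=O(L^{-2})\quad\text{for }|z|\le L/2,\]
and so $\partial_z\partial_{\bar z}u=O(L^{-2})$ there. On the boundary circle $R\varrho\asymp1$, so $\tilde u$ is bounded by \eqref{udecay}. Hence $u$ differs by a bounded amount from the constant $u_\infty(L/2)$ on the whole disc. For $|z|\le L/4$ this gives
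\[\partial_zu=O(1/L),\qquad R^2e^{-\alpha_a(u)}=O(L^{-2})\quad(a=0,\dots,k).\]
In particular, the connections converge to $d+\zeta^{-1}\phi\,dz$ on compact sets.

Now pass to the flat frame, with $\zeta$ in a compact set. By the estimates just obtained for $|z|\le L/4$, and by \eqref{udecay} for $|z|\geq L/4$, the connection has the form
\[d+\zeta^{-1}\Lambda\,dw+O(\varrho^{-1}+R^2)\]
outside a fixed compact set. The limiting connection has the same form, with error $O(\varrho^{-1})$ wherever $\varrho\geq m/4$. Thus \eqref{ineq} holds for the eigenspaces of $\Lambda$ and the constant norm, with $g=c/|\zeta|$ and $\varepsilon=O(\varrho^{-1}+R^2)$.

Fix a central ray lying far out, so that $4\varepsilon<g$ on it for all small $R\ge0$. Although $\varepsilon$ is no longer integrable, the growth rate $2\varepsilon$ inside the cone $B\le A$ is still smaller than the rate $g/2$ outside it. As in Lemma \ref{recessive}, exactly one line of flat sections stays in the cone. It is the line of fastest decay, and it is holomorphic in $\theta$. The cone is closed, so the recessive lines for $R>0$ converge to those for $R=0$.

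For $R=0$ and small $|\zeta|$, the same cone argument applies along the entire lines crossing the intervals $I_s$. So the pairings in \eqref{cross} do not vanish identically, and the cross-ratios converge away from a discrete set of values of $\theta$. By continuity, on the real line the functions $y_{a,s}$ of the limiting connection coincide with the limiting solution of the TBA. \qed

\end{document}
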